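\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\FC}{\textsc{$\F$-minor cover}}
\newcommand{\poly}{\mathrm{poly}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{reduction}{Reduction Rule}
\newenvironment{proofof}{\noindent\textit{Proof of claim. }}{\hfill$\Diamond$\medskip}
\newenvironment{reminder}[1]{\medskip\noindent\textbf{Reminder of #1 }\em}{\par}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{\textbf{A polynomial kernel\\ for the \FC{} problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite set $\F$ of graphs, the parameterized \FC{} problem asks whether at most $k$ vertices can be deleted from an input graph so that no member of $\F$ remains as a minor. It expresses vertex deletion to any proper minor-closed class. A polynomial kernel has been known since 2012 when $\F$ contains a planar graph, and it has been a central question in kernelization whether one exists for every $\F$. We give a randomized polynomial kernel for every $\F$. The kernel is a minor of the input. It follows that, for every minor-closed class, the minor-minimal graphs that are more than $k$ vertex deletions away from the class have size polynomial in $k$.
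\end{abstract}

\section{Introduction}

Fix a finite set $\F$ of graphs. An instance of \FC{}, also called \textsc{$\F$-minor-free deletion}, consists of a graph $G$ and a parameter $k$. The question is whether some set of at most $k$ vertices meets every minor model of every member of $\F$. By the Graph Minor Theorem~\cite{RS20}, vertex deletion to any proper minor-closed class has this form. Examples are \textsc{Vertex Cover}, \textsc{Feedback Vertex Set}, \textsc{Treewidth-$t$ Vertex Deletion}, \textsc{Vertex Planarization}, and deletion to graphs of a given genus or without a $K_t$ minor.

All these problems are fixed-parameter tractable~\cite{RS13,RS20}, and can be solved in $2^{k^{O(1)}}\cdot n^{3}$ time~\cite{SST2}. When $\F$ contains a planar graph, the target class has bounded treewidth and protrusion replacement becomes effective. Kim, Paul and Philip~\cite{KPP} used it to obtain a single-exponential algorithm for $\F=\{K_4\}$, and this was soon extended to all such families~\cite{FLMS,KLP}.

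In this paper we ask how far reduction rules alone can shrink an instance. A \emph{polynomial kernel} is a polynomial-time algorithm which produces an equivalent instance of size $k^{O(1)}$. Fomin, Lokshtanov, Misra and Saurabh~\cite{FLMS} gave one for every $\F$ that contains a planar graph, and left the general case open. The exponent has to depend on $\F$ unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$~\cite{GJLS}. Without a planar member in $\F$, a solution may cut through a graph of large treewidth, and protrusions no longer suffice. For \textsc{Vertex Planarization}, Jansen and W{\l}odarczyk~\cite{JW} found a constant-factor \emph{approximate} polynomial kernel. Sharma and W{\l}odarczyk~\cite{SW} record the exact question as a major open problem even in that case. We prove the following.

\begin{theorem}\label{th:kernel}
For every finite set $\F$ of graphs there is a randomized polynomial-time algorithm which, given an $n$-vertex graph $G$ and an integer $k$, outputs a minor $G^*$ of $G$ with $(k+2)^{O(1)}$ vertices. If $(G,k)$ is a \textsc{YES}-instance of \FC{}, then so is $(G^*,k)$. If it is a \textsc{NO}-instance, then so is $(G^*,k)$ with probability at least $1-2^{-n}$.
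\end{theorem}

The graphs in $\F$ need not be connected. Since the output is a minor and $k$ is unchanged, we also obtain a purely combinatorial statement. A graph is a \emph{$k$-apex} of a class $\mathcal G$ if the deletion of at most $k$ vertices puts it in $\mathcal G$.

\begin{theorem}\label{th:obs}
For every minor-closed class $\mathcal G$, each minor-minimal graph that is not a $k$-apex of $\mathcal G$ has $(k+2)^{O(1)}$ vertices.
\end{theorem}

This was known when $\mathcal G$ excludes a planar graph~\cite{FLMS}. The general bound of Sau, Stamoulis and Thilikos~\cite{SST1} is four-fold exponential in $k$.

Our algorithm repeatedly deletes or contracts an edge, and it rests on three ingredients. First, we find a region in which many small sets contain as many rooted minors as the whole region. There a solution can be pushed towards the boundary, much as a cut is pushed to an important separator~\cite{Marx}. This extends the classical pumping along linked separations of bounded order (see~\cite{Lag}) to boundaries of unbounded size. Second, we compute a large set of edges of which every optimal solution leaves nearly all in a \emph{constant} number of parts. The recursion on heavy sets with small boundary follows the sparsifiers of Pilipczuk et al.~\cite{PPSL} and Wahlstr\"om~\cite{Wah}; see also~\cite{ESW}. To avoid losing a polynomial factor at every scale, we prove a polynomial counterpart of the anti-isolation lemma (see~\cite{PW}) for sets whose boundary can be routed through the set itself. Finally, we select the edge by a tensor-power argument in the manner of Kratsch and Wahlstr\"om~\cite{KW}, with linkages represented by harmonic functions (compare~\cite{Fom}). Their argument makes a vertex undeletable. Ours decides between deleting and contracting an edge, using the fact that a sum of integral elements is integral.

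\section{Notation and preliminaries}

Graphs are finite, simple and undirected. We assume that $\F\neq\emptyset$ and that its members have at most $h$ vertices, where $h\ge2$. Constants may depend on $\F$, and $\poly(k)$ stands for $(k+2)^{O(1)}$. An \emph{$\F$-minor} is a minor that belongs to $\F$. A \emph{solution} of $G$ is a set $X$, of any size, such that $G-X$ has no $\F$-minor. A vertex set is \emph{connected} if it induces a connected graph. Statements marked with $\star$ are proved in the appendix.

\head{Linkages.} A \emph{linkage} is a set of vertex-disjoint, possibly trivial, paths. A set $Z$ is \emph{linked} to $T$ if there are $|Z|$ disjoint paths from $Z$ to $T$. A separator may meet the sets it separates. We use Menger's theorem freely, together with two standard facts. The maximum number of disjoint $B$--$T$ paths is a submodular function of $B$. Among the minimum $B$--$T$ separators one is \emph{closest to $T$}: it separates from $T$ every vertex that any of the others does.

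\head{Minors and folios.} A \emph{rooted graph} has an ordered list of distinct roots. Its \emph{rooted minors} arise by deleting edges, deleting non-roots, and contracting edges that do not join two roots. Its \emph{folio} is the set of its rooted minors with at most $h$ non-roots. The size of the folio does not depend on the order of the roots. If two rooted graphs have the same folio, then gluing a third graph to their roots creates an $\F$-minor in both cases or in neither. For a constant number of roots, folios have constant size and can be computed in polynomial time~\cite{RS13}. We need five further known results.

\begin{itemize}
\item[(K1)] There is an integer $\kappa$ such that every $K_h$-minor-free graph on $n$ vertices has at most $\kappa n$ edges~\cite{Mader}.
\item[(K2)] There is a constant $t_0$ such that every graph of treewidth at least $t_0$ has a vertex whose deletion preserves all minors on at most $h$ vertices~\cite{RS13,RS22}.
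\item[(K3)] For every $g$ there is $g'$ with the following property~\cite{MSW}. Let $|Z|=g$, and suppose that some tangle of order at least $g'$ has no separation of order less than $g$ with $Z$ in its small side. Then there is a $g\times g$ grid minor in which each branch set of the first row contains a vertex of $Z$.
\item[(K4)] Given $G$, $p$ and $r$, a randomized polynomial-time algorithm finds, with high probability, a $K_p$ minor, a tree decomposition of width $(p+r)^{O(1)}$, or a set $S$ of $p^{O(1)}$ vertices and a flat $r$-wall in $G-S$~\cite{FHL,CC,KTW}. We use flatness only as follows: in $G-S$, the perimeter of each interior subwall separates the part of the wall inside it from the part outside.
\item[(K5)] Given a $K_h$-minor-free graph and a vertex set $\Omega$, the minimum of the ratio $|A\cap B|/\min(|A\cap\Omega|,|B\cap\Omega|)$ over all separations $(A,B)$ can be approximated in polynomial time within a constant factor, and a corresponding separation found~\cite{FHL}.
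\end{itemize}

\head{Fans.} A \emph{$K$-fan} consists of $K$ disjoint paths and $K$ disjoint connected sets, such that every path meets every set and no set contains the first vertex of a path. These first vertices are the \emph{ends} of the fan. We fix a constant $K$ for which the next two lemmas hold.

\begin{lemma}[$\star$]\label{lem:essential}
If a graph $J$ has an $\F$-minor and contains a $K$-fan, then $J-z$ has an $\F$-minor for some end $z$ of the fan.
\end{lemma}

\begin{lemma}[$\star$]\label{lem:three}
A graph that contains three $K$-fans which have the same ends and are otherwise disjoint has a $K_h$ minor.
\end{lemma}

Throughout the paper we put
\[ c=16K,\qquad s=640\kappa c,\qquad d=32Ks^2 . \]
Two larger constants $\omega$ and $D$ are chosen in Appendix~\ref{app:few}.

\head{Nests.} A \emph{nest} of depth $L$ and degree $m$ consists of a set $S\subseteq V(G)$ and a complete $m$-ary tree of depth $L$. The nodes of the tree are connected vertex sets of $G-S$, called \emph{cells}. Neighborhoods $N(\cdot)$ and $N[\cdot]$ are taken in $G-S$ unless we write $N_G$. If $P'$ is a child of $P$, then $P\setminus P'$ is a \emph{layer}. A \emph{hub} is a vertex of $S$ adjacent to the root cell. We require the following.
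\begin{itemize}
\item[(N1)] The children of a cell $P$ are pairwise disjoint, and $N[P']\subseteq P$ for each child $P'$. Every leaf contains a \emph{designated edge}.
\item[(N2)] Either every layer is connected, or every layer has exactly two components, a left and a right one. In the second case, along any root-leaf path no edge joins a left component to a right component.
\item[(N3)] For any $h$ hubs, there are $k+h$ disjoint connected sets outside $S$ and the root cell, each adjacent to all $h$ of them.
\end{itemize}
By (N2), the part of the root cell outside a cell $Q$ falls into one or two \emph{sides} of $Q$, with no edge between them. By (N3), a solution of size at most $k$ leaves fewer than $h$ hubs undeleted, as otherwise a $K_{h,h}$ minor survives. This remains true if $G$ is modified inside the root cell. We call the undeleted hubs the \emph{surviving hubs} of the solution.

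A nest is \emph{narrow} if its root cell induces a $K_h$-minor-free graph. It is \emph{flat} if every layer $P\setminus P'$ contains $m$ disjoint connected sets, called \emph{rings}, each separating $P'$ from $N(P)$ in $G-S$, and any two rings inside a cell are joined by $m$ disjoint paths in that cell.

\section{The algorithm}

While the graph is large, the algorithm either removes a redundant component or builds a nest and modifies one of its designated edges. The first rule is a marking rule of the kind used in~\cite{FLMS}.

\begin{reduction}[$\star$]\label{rule:comp}\textup{\textbf{(Component rule)}}
Let $Z\subseteq V(G)$. For each $A\subseteq Z$ with $|A|\le h$, group the components $C$ of $G-Z$ with $A\subseteq N_G(C)$ by the folio of $G[C\cup A]$ rooted at $A$. Mark $k+|Z|+h^2+1$ components in each group, or all of them if there are fewer. Delete an unmarked component.
\end{reduction}

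The rule preserves the answer. If it does not apply to a set $Z$ of size $\poly(k)$, then $G-Z$ has $\poly(k)$ components.

\begin{lemma}[$\star$]\label{lem:nest}
Let $L$ and $a$ be constants. If $|V(G)|$ exceeds a suitable polynomial in $k$, a randomized polynomial-time algorithm finds, with high probability, one of the following:
\begin{itemize}
\item[(a)] a set $Z$ to which Rule~\ref{rule:comp} applies;
\item[(b)] a $K_{k+h}$ minor, or $k+1$ disjoint $K_h$ minors;
\item[(c)] a number $w$ with $k+2\le w\le \poly(k)$ and a flat or narrow nest of depth $L$ and degree $w^a$, such that $|S|\le w$ and, in the narrow case, $|N(P)|\le w$ for every cell $P$.
\end{itemize}
\end{lemma}

From now on a nest as in (c) is fixed.

\subsection{Exchanging solutions}

Fix a set $A$ of fewer than $h$ hubs.

\head{Types.} The \emph{collar} $Q^+$ of a cell $Q$ is its ancestor $3d$ levels up. Number the layers between them $\Lambda_1,\dots,\Lambda_{3d}$, going outwards. By (N1), no edge skips a layer. Let $q$ assign a number $q_\sigma\ge0$ to each side $\sigma$, with sum at most $c$. Suppose that on each side $\sigma$ these layers contain $q_\sigma$ disjoint paths from $\Lambda_1$ to $\Lambda_{3d}$. Choose such a linkage whose set of edges between different layers is inclusion-minimal. Split each path at its first vertex in $\Lambda_{2d}$ into a \emph{head} and a \emph{tail}.

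No tail returns to $\Lambda_d$. Otherwise let $f$ be an edge of a tail between $\Lambda_{d+1}$ and $\Lambda_d$, on side $\sigma$. Any set of fewer than $q_\sigma$ vertices misses some $\Lambda_i$ with $d<i\le 2d$. It also misses the segment of some path up to its first visit to $\Lambda_i$, and the segment of some path from its last visit to $\Lambda_i$. These segments avoid $f$, and $\Lambda_i$ is connected on side $\sigma$. By Menger's theorem $f$ is not needed, a contradiction.

The \emph{$q$-extension} of $Q$ is the subgraph of $G$ induced by $Q\cup\Lambda_1\cup\dots\cup\Lambda_d\cup A$ and the heads. Its roots are the last vertices of the heads, and $A$. The tails meet it only in roots. The \emph{$A$-type} of $Q$ records, for each $q$, whether the $q$-extension exists and, if so, the size of its folio. There are constantly many types, and they can be computed in polynomial time.

\head{Frames.} A \emph{frame} is a chain of cells $O_0\supset\dots\supset O_{c+1}\supset P$ of the same $A$-type, at least $3d+2$ levels apart. A \emph{core} is a non-leaf cell of this type whose collar lies in $P$. Fix a frame and an edge $e=uv$ in $P$, and let $G'$ be $G-e$ or $G/e$. Sets containing both or neither of $u,v$ are identified with their images in $G'$.

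\begin{lemma}\label{lem:replace}
Let $G''\in\{G,G'\}$ and let $J_1,J_2$ be subgraphs of $G''$ with $V(J_1)\cap V(J_2)=Z\cup A$, where $Z\cap A=\emptyset$ and $|Z|\le c$. Assume that $V(J_1)\subseteq N[P]\cup A$ and that $J_2$ contains no hub outside $A$. Let $J_0$ be a rooted minor of $J_1$, with roots $Z\cup A$, in which no edge other than $e$ is contracted. Suppose that there is a core $Q$ such that $Q^+$ avoids $Z\cup\{u,v\}$, $J_0$ contains $G[Q^+\cup A]$, and $Z$ is linked to $Q$ in $J_0-A$. If $J_1\cup J_2$ has an $\F$-minor, then so does $J_0\cup J_2$.
\end{lemma}
\begin{proof}
Let $O_i'$ be the child of $O_i$ that contains $P$. Let $\mu_i$ be the maximum number of disjoint paths in $J_2-A$ from $Z$ to the complement of $O_i'$. As $\mu_0\le\dots\le\mu_{c+1}\le c$, we have $\mu_{i-1}=\mu_i$ for some $i$. Take a separator $Z^*$ of size $\mu_i$ for the latter paths. Let $H$ be the set reachable from $Z\setminus Z^*$ in $J_2-A-Z^*$. Then $H\cup Z^*\subseteq O_i$. Each of the $\mu_{i-1}$ paths has exactly one vertex in $Z^*$, lies in $H$ before that vertex, and avoids $H$ after it.

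Add $J_2[H\cup Z^*\cup A]$ to both $J_0$ and $J_1$, delete $H$ from $J_2$, and rename $Z^*$ as $Z$. The two unions are unchanged and $Z$ is still linked to $Q$. Now $V(J_1)\subseteq O_i\cup A$, and $Z$ has disjoint \emph{outward paths} which meet $J_1$ only in $Z$ and cross all layers of $O_i^+\setminus O_i$. Let $q_\sigma$ be the number of vertices of $Z$ on side $\sigma$ of $Q$. The outward paths avoid $Q$, so they stay on their sides. So do the paths from $Z$ to $Q$, until they reach $Q$. Hence the $q$-extensions of $Q$ and $O_i$ exist.

On side $\sigma$, the $q_\sigma$ outward paths and the $q_\sigma$ heads of $O_i$ all meet the layers $\Lambda_1,\dots,\Lambda_d$ of $O_i$. Stop the outward paths at $\Lambda_d$. Fewer than $q_\sigma$ vertices miss one such path, one head and one layer. Thus $Z$ is linked to the last vertices of the heads within the union of these paths, heads and layers. So $J_1$ is a rooted minor of the $q$-extension of $O_i$, up to the order of the roots.

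Apply the same argument to the paths from $Z$ to $Q$, stopped at the layer $\Lambda_{2d+1}$ of $Q$, the tails of $Q$, and its layers $\Lambda_{2d+1},\dots,\Lambda_{3d}$. It shows that the $q$-extension of $Q$ is a rooted minor of $J_0$, again up to order. The two extensions have folios of equal size, and hence so do $J_0$ and $J_1$. The folio of $J_0$ is contained in that of $J_1$, so they are equal.
\end{proof}

\head{Parts.} A \emph{region} is a pair $(R,T)$ with $T\subseteq R\subseteq N[P]$ and $N(R\setminus T)\subseteq T$. Assume that $u,v\in R\setminus T$, and let $X$ be a solution of $G'$ with surviving hubs $A$. A \emph{part} for $X$ is a pair $(V,Y)$ of vertex sets of $G'[R]-X$ such that:
\begin{itemize}
\item $V\cap T\subseteq Y\subseteq V$, and all neighbors of $V\setminus Y$ in $G'[R]$ lie in $V\cup X$;
\item there is a core $Q$ whose collar lies in $V\setminus Y$ and avoids $u,v$, such that any $c$ or fewer vertices of $Y$ are linked to $Q$ in $G'[V]$.
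\end{itemize}
The vertices of $Y$ are the \emph{ports}. Put $B=V\cup(X\cap R)$. Let $C$ be the minimum $B$--$T$ separator of $G'[R]$ closest to $T$, and let $\bar B\supseteq B\cup C$ be the set of vertices it separates from $T$. The part \emph{absorbs} $e$ if the images of $u$ and $v$ lie in $\bar B$ and, in case $G'=G/e$ and the contracted vertex lies in $C$, one of $u,v$ has no neighbor in $R\setminus \bar B$. In that last case we identify the contracted vertex with the other end of $e$. So when $e$ is absorbed, $G$ and $G'$ differ only within $\bar B\cup S$, and in both graphs $C\cup S$ separates $\bar B$ from the remaining vertices.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $(V,Y)$ be a part for $X$. Take a maximum $B$--$T$ linkage in $G'[R]$ whose paths meet $B$ only in their first vertices, and suppose that $\ell$ of the paths start in $X$. Then $G'$ has a solution of size $|X\setminus R|+\ell\le |X|$. If the part absorbs $e$, then so does $G$.
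\end{lemma}
\begin{proof}
Let $G''$ be $G'$ or $G$, respectively. Each path contains exactly one vertex of $C$. Let $X'$ consist of $X\setminus R$ and the vertices of $C$ on the paths that start in $X$. The other paths start in $Y$ and avoid $X$. Following them backwards and continuing in $V$, we see that any $c$ or fewer vertices of $C\setminus X'$ are linked to $Q$ in $G'[\bar B]-X-X'$. Also, $Q^+$ avoids $X\cup C$.

Suppose that $G''-X'$ has an $\F$-minor. For $Z\subseteq C\setminus X'$, obtain $J_Z$ from $G''-X'$ by deleting all edges from $C\setminus Z$ to the complement of $\bar B\cup A$. Choose $Z$ minimal such that $J_Z$ has an $\F$-minor. Then $J_Z-z$ has none for any $z\in Z$. If $|Z|\ge 2K$, link $2K$ vertices of $Z$ to $Q$. Then $K$ of the paths lie on one side of $Q$ and form a $K$-fan with the layers of its collar, contrary to Lemma~\ref{lem:essential}. So $|Z|\le c$.

Let $J_1=G''[\bar B\cup A]$ and $J_0=G'[\bar B\cup A]-X$. Let $J_2$ be $G'-X-(\bar B\setminus Z)$ without the edges inside $Z\cup A$. Then $J_1\cup J_2$ contains $J_Z$. By Lemma~\ref{lem:replace}, the subgraph $J_0\cup J_2$ of $G'-X$ has an $\F$-minor, a contradiction.
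\end{proof}

\subsection{Reduction rules}

An \emph{operation} is the deletion or the contraction of a designated edge. It is \emph{$A$-safe} if the following holds: whenever the resulting graph $G'$ has a minimum solution of size at most $k$ with surviving hubs $A$, the instance $(G,k)$ is a \textsc{YES}-instance. The three rules below only \emph{select} $A$-safe operations. Section~\ref{sec:analysis} explains which one is carried out.

Given a frame, let $r(Q)$ be the maximum number of disjoint paths from $Q\subseteq P$ to $N(P)$ in $G-S$. A \emph{batch} for $A$ consists of a frame, a cell $P'$ strictly below $P$, and a set $\Omega$ of designated edges. Each $f\in\Omega$ lies in a chain of cores $Q_0(f)\supset\dots\supset Q_\omega(f)$, at least $3d+2$ levels apart. We call $Q_0(f)$ and $Q_0(f)^+$ the core and the collar \emph{of $f$}. These collars must be pairwise disjoint and strictly below $P'$, and we require
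\[ \min\{\omega,r(Q_i(f))\}=\min\{\omega,r(P')\}\qquad\text{for all $i$ and $f$.} \]
None of the rules looks at $A$. So the selected operation is $A$-safe for every $A$ for which the input is a batch.

\begin{reduction}\label{rule:flat}\textup{\textbf{(Flat rule)}}
If the nest is flat of degree at least $k+K+3$ and $|\Omega|\ge k+2$, select the deletion of any $e\in\Omega$.
\end{reduction}

\begin{lemma}\label{lem:flat}
Rule~\ref{rule:flat} selects an $A$-safe operation.
\end{lemma}
\begin{proof}
Let $X$ be a solution of $G-e$ with $|X|\le k$ and surviving hubs $A$, and suppose that $G-X$ has an $\F$-minor. Take $K$ rings that avoid $X$ in the outermost layer between $P$ and $P'$. Among the subgraphs of $G-X$ that contain the graphs induced by these rings and have an $\F$-minor, let $M$ have the fewest edges. If $M-A$ had $K$ disjoint paths from $P'$ to $N(P)$, they would form a $K$-fan with the rings, and by Lemma~\ref{lem:essential} one of its ends could be deleted. So there are fewer than $K$ such paths. The same is then true of $J-A$, where $J=M\cup(G[P'\cup A]-X)$.

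Let $Q$ be the core of another edge of $\Omega$ whose collar avoids $X$. Let $Z$ be a minimum separator between $Q$ and the complement of $P$ in $J-A-e$, so $|Z|<K$. Call a ring in $P'$ \emph{intact} if it avoids $X\cup Z\cup\{u,v\}$. Every layer in $P'$ has an intact ring. Some intact ring lies in $Q$, and any two are joined by a path in $P'$ that avoids the same set. Every path from $Q^+\cup\{u,v\}$ to the complement of $P$ in $J-A-e$ meets an intact ring, and therefore meets $Z$ afterwards. So $Q^+\cup\{u,v\}$ is separated by $Z$ from the complement of $P$, and it avoids $Z$ because $Z$ is minimum.

Let $J_1$ be the subgraph of $J$ induced by $A$ and all vertices so separated, including $Z$. Let $J_2$ be induced by $Z\cup A$ and the other vertices, and let $J_0=J_1-e$. Lemma~\ref{lem:replace} gives an $\F$-minor in $G-e-X$, a contradiction.
\end{proof}

\begin{reduction}\label{rule:low}\textup{\textbf{(Small cut rule)}}
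Suppose that $r(P')<\omega$ and $|\Omega|\ge 2k+2$. Pick $e\in\Omega$. For $2k+1$ other edges $f\in\Omega$, fix a maximum linkage from $Q_\omega(f)$ to $N(P)$. If most of these linkages use $e$, select its contraction. Otherwise select its deletion.
\end{reduction}

\begin{lemma}\label{lem:low}
Rule~\ref{rule:low} selects an $A$-safe operation.
\end{lemma}
\begin{proof}
Use the region $(R,T)=(N[P],N(P))$. Let $X$ be a solution of $G'$ with $|X|\le k$ and surviving hubs $A$. At least $k+1$ of the linkages survive in $G'$. Choose $f$ whose linkage survives and whose collar avoids $X$, and write $Q_i=Q_i(f)$.

The maximum number of disjoint $Q_i$--$T$ paths in $G'[R]-X$ is less than $\omega$ and does not increase with $i$. So it is the same for some $i$ and $i+1$. Let $Y$ be a minimum $Q_i$--$T$ separator in this graph, and $V$ the set it separates from $T$. Then $Y$ is linked to $Q_{i+1}$ in $G'[V]$. It avoids $Q_{i+1}^+$, since $N[Q_{i+1}^+]\subseteq Q_i$. Hence $(V,Y)$ is a part.

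In $G'[R]$, the sets $Q_\omega\subseteq P'$ have equally many disjoint paths to $T$, and $Q_\omega\subseteq B$. By submodularity, adding $P'$ to $B$ does not increase the number of disjoint paths. Thus $P'\subseteq\bar B$. So the part absorbs $e$, and Lemma~\ref{lem:exchange} applies.
\end{proof}

In the remaining case no single part need absorb $e$. The next lemma allows us to work with a constant number of parts.

\begin{lemma}[$\star$]\label{lem:few}
Consider a batch in a narrow nest, with $r(P')\ge\omega$ and $|\Omega|\ge(k+2)|N(P)|^D$. In polynomial time, and without using $A$, one can find a region $(R,T)$ and a set $\Omega^*\subseteq\Omega$ with the following properties, where $b=|T|$.
\begin{itemize}
\item[(a)] The collars of the edges of $\Omega^*$ lie in $R\setminus T$, and $|\Omega^*|\ge 4b^{s^2}$.
\item[(b)] Let $G'$ arise by deleting or contracting an edge of $\Omega^*$. Let $X$ be a minimum solution of $G'$ with $|X|\le k$ and surviving hubs $A$. Then there are at most $s$ parts for $X$ such that all but at most $\ell=\lfloor|\Omega^*|/(4b^{s^2})\rfloor$ edges of $\Omega^*$ lie inside one of them.
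\end{itemize}
\end{lemma}

\head{Harmonic functions.} Give each vertex $z$ and each edge $zz'$ of $G[R]$ an independent random weight $\lambda_z$ or $\lambda_{zz'}$, drawn uniformly from a range $\{1,\dots,2^{n^{O(1)}}\}$. For $x\in\mathbb Q^R$ let
\[ (\Delta x)(z)=\lambda_z x(z)+\sum_{zz'\in E(G[R])}\lambda_{zz'}\bigl(x(z)-x(z')\bigr). \]
Let $\Hm$ be the space of all $x$ with $\Delta x=0$ outside $T$. As $\Delta$ is positive definite, $\dim\Hm=b$, and a function in $\Hm$ that vanishes on a set $C$ vanishes on everything that $C$ separates from $T$. For an edge $f=zz'$, oriented arbitrarily, put $\delta_f(x)=x(z)-x(z')$.

The tensor powers $(\delta_f|_\Hm)^{\otimes s^2}$ lie in a space of dimension $b^{s^2}$. Remove successively from $\Omega^*$ sets $I_1,\dots,I_{2\ell+1}$, each indexing a basis of the span of the tensors still present. Fewer than $|\Omega^*|$ edges are removed. Let $e=uv$ be a remaining edge. Its tensor is spanned by those of each $I_j$.

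Put $\iota(x)=(\Delta x)(u)$. Consider the functions with $\Delta x=0$ outside $T\cup\{u,v\}$ and $(\Delta x)(u)+(\Delta x)(v)=0$. Among them, let $\Hm^-$ be given by $\iota=\lambda_e\delta_e$, and $\Hm^/$ by $\delta_e=0$. These are the analogues of $\Hm$ for $G[R]-e$ and $G[R]/e$. In both spaces the kernel of $\iota$ is $\Hm_0=\{x\in\Hm:\delta_e(x)=0\}$.

For $I\subseteq\Omega^*$, we view each $x$ as the function $f\mapsto\delta_f(x)$ on $I$, and multiply such functions pointwise. An operation on $e$, with space $\Hm'\in\{\Hm^-,\Hm^/\}$, is \emph{blocked} on $I$ if some $\varphi\in\Hm'\setminus\Hm_0$ satisfies on $I$ an equation
\begin{equation}\label{eq:integral}
\varphi^s+p_1\varphi^{s-1}+\dots+p_s=0,
\end{equation}
where $p_i$ is a homogeneous polynomial of degree $i$ in elements of $\Hm_0$. The condition does not depend on the choice of $\varphi$. It can be tested by solving a linear system of polynomial size.

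\begin{lemma}\label{lem:notboth}
On each $I_j$, at most one of the two operations on $e$ is blocked.
\end{lemma}
\begin{proof}
Suppose that $\varphi\in\Hm^-\setminus\Hm_0$ and $\psi\in\Hm^/\setminus\Hm_0$ both satisfy equations~\eqref{eq:integral}. Scale them so that $\iota(\varphi)=-\iota(\psi)$. Then $\chi=\varphi+\psi$ lies in $\Hm$, and $\delta_e(\chi)=\delta_e(\varphi)\ne0$.

If two monic polynomials of degree $s$ have roots $\alpha_i$ and $\beta_{i'}$, then each coefficient of $\prod_{i,i'}(t-\alpha_i-\beta_{i'})$ is a universal weighted homogeneous polynomial in their coefficients. So on $I_j$, the function $\chi$ satisfies an equation of the form~\eqref{eq:integral} with $s^2$ in place of $s$. Its left side is homogeneous of degree $s^2$ in elements of $\Hm$, so its value at $f$ is linear in $(\delta_f|_\Hm)^{\otimes s^2}$. Therefore it vanishes at $e$ too. But its value at $e$ is $\delta_e(\chi)^{s^2}\neq0$.
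\end{proof}

\begin{reduction}\label{rule:alg}\textup{\textbf{(Large cut rule)}}
In the situation of Lemma~\ref{lem:few}, select an operation on $e$ that is blocked on at most $\ell$ of the sets $I_1,\dots,I_{2\ell+1}$.
\end{reduction}

\begin{lemma}\label{lem:alg}
Except with exponentially small probability, Rule~\ref{rule:alg} selects an $A$-safe operation.
\end{lemma}
\begin{proof}
Let $G'$ be the resulting graph and $\Hm'$ its space.

\begin{claim}
If a part $(V,Y)$ does not absorb $e$, then some $\varphi\in\Hm'$ vanishes on $V$ and has $\iota(\varphi)=1$.
\end{claim}
\begin{proofof}
It suffices that the defining equations of $\Hm'$, the evaluations at the vertices of $C$, and $\iota$ are linearly independent. We show this for one choice of non-negative weights. Then some maximal minor of the system is a nonzero polynomial of degree at most $n$ in the weights. By the Schwartz--Zippel lemma it is nonzero for the random weights, simultaneously for all operations and all such sets $C$, except with exponentially small probability.

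We give weight $1$ to all vertices, to $e$, and to the edges of a linkage to $T$ specified below, and weight $0$ to the other edges. The paths are stopped at their first vertex in $T$. The defining equations are independent, by positive definiteness. Each path in $G'[R]$ supports a function of $\Hm'$ that is positive and strictly increasing along the path and zero elsewhere. As $C$ is closest to $T$, the set $C\cup\{z\}$ is linked to $T$ for every $z\notin\bar B$.

If $G'=G-e$, we may assume $u\notin\bar B$, and we link $C\cup\{u\}$ to $T$. The function on the path of $u$ vanishes on $C$ and has $\iota=\delta_e\ne0$. The functions on the other paths take independent values on $C$.

Let $G'=G/e$, with contracted vertex $z$. If $z\notin\bar B$, link $C\cup\{z\}$ to $T$. The path of $z$ starts with an edge at only one of $u,v$, so its function has $\iota\neq0$, and we conclude as before.

Otherwise $z\in C$, and both $u$ and $v$ have neighbors outside $\bar B$. Then $(C\setminus\{z\})\cup\{u,v\}$ is linked to $T$ in $G[R]-e$. Indeed, a separator of size at most $|C|$ would have image $C$ in $G'$, as $C$ is closest to $T$. So it would contain only one of $u,v$, and the other would still reach $T$. The paths of $u$ and $v$ together support a function of $\Hm'$ with value $1$ at $u$ and $v$. They also support one with value $0$ at $u,v$ and values $1$ and $-1$ at the next vertices, which has $\iota\ne0$. Independence follows.
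\end{proofof}

Let $X$ and its parts be as in Lemma~\ref{lem:few}(b). The operation is unblocked on at least $\ell+1$ disjoint sets. So it is unblocked on some $I_j$ each of whose edges lies inside a part. Suppose that no part absorbs $e$. The claim gives one function for each part, and their product vanishes on $I_j$. These functions differ from one another by elements of $\Hm_0$. Repeating a factor if there are fewer than $s$, we obtain an equation~\eqref{eq:integral}, a contradiction. So some part absorbs $e$, and Lemma~\ref{lem:exchange} applies.
\end{proof}

\subsection{Algorithm and complexity analysis}\label{sec:analysis}

Different sets of surviving hubs could call for different operations on the same edge. As there are only two operations, it is enough to reconcile these sets in pairs.

\begin{lemma}\label{lem:all}
For suitable constants $L$ and $a$, given a nest as in Lemma~\ref{lem:nest}(c), one can find in polynomial time an operation which, except with exponentially small probability, is $A$-safe for every set $A$ of fewer than $h$ hubs.
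\end{lemma}
\begin{proof}
Fix two such sets $A$ and $A'$, possibly equal. Call a leaf \emph{settled} once we know an operation on its designated edge that is both $A$-safe and $A'$-safe.

On a root-leaf path, consider the cells at levels that are multiples of $3d+2$, other than the root and the leaf. If $L$ is large, then $c+3+(\omega+1)(\omega+2)$ of them have the same $A$-type and the same $A'$-type. The first $c+3$ form a frame. Among the others, $\omega+2$ have the same value of $\min\{\omega,r(\cdot)\}$. Call them $P'\supset Q_0\supset\dots\supset Q_\omega$. Make this choice for every leaf, and group the leaves by the chosen levels and the cell $P'$.

Put $m_0=(2k+2)w^D$. Suppose that a group has unsettled leaves in $m_0$ different collars $Q_0^+$. One designated edge from each gives a batch for both $A$ and $A'$. One of Rules~\ref{rule:flat}--\ref{rule:alg} applies to it and settles a further leaf. Repeat as long as possible. Each $P'$ has at least $w^a$ descendants at the level of the collars, and there are at most $2^L$ choices of levels. So at most a fraction $2^Lm_0/w^a$ of the leaves stays unsettled.

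There are $w^{O(1)}$ pairs $(A,A')$. For large $a$, some leaf is thus settled for all pairs. If deleting its edge was found to be $A$-safe for every $A$, we return the deletion. Otherwise fix $A$ for which it was not. Then for every $A'$, the operation found for $(A,A')$ is the contraction, and we return it.
\end{proof}

\begin{reminder}{Theorem~\ref{th:kernel}}
For every finite $\F$, the \FC{} problem has a randomized polynomial kernel with one-sided error whose output is a minor of the input.
\end{reminder}
\begin{proof}
Take $L$ and $a$ from Lemma~\ref{lem:all}. While the graph exceeds the size bound of Lemma~\ref{lem:nest}, run the algorithm of that lemma and act according to its outcome:
\begin{itemize}
\item[(a)] apply Rule~\ref{rule:comp};
\item[(b)] output $K_{k+h}$, or the disjoint union of $k+1$ copies of $K_h$, and stop;
\item[(c)] carry out the operation given by Lemma~\ref{lem:all}.
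\end{itemize}
When the loop ends, output the current graph. Should the algorithm of Lemma~\ref{lem:nest} fail, output the empty graph.

Every step passes to a minor, so a \textsc{YES}-instance remains one. In (b), both the graph and the output are \textsc{NO}-instances. In (c), a minimum solution of $G'$ of size at most $k$ has fewer than $h$ surviving hubs, so safety implies that $(G,k)$ is a \textsc{YES}-instance. There are $O(n^2)$ rounds, each taking polynomial time. Repeating the randomized subroutines and taking a large enough range of weights makes the total error probability at most $2^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:obs}]
We may assume that $\mathcal G$ is not the class of all graphs. Let $\F$ be its finite set of excluded minors~\cite{RS20}, and let $G$ be a minor-minimal graph that is not a $k$-apex of $\mathcal G$. With positive probability, Theorem~\ref{th:kernel} yields a minor of $G$ with $\poly(k)$ vertices that is not a $k$-apex. By minimality this minor is $G$.
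\end{proof}

\section{Conclusion and open problems}

The exponent of our kernel is very large. It depends on the constants in (K2) and (K3) and on the number of folios. Some dependence on $\F$ is unavoidable~\cite{GJLS}, but it would be interesting to obtain a moderate exponent for concrete classes, such as the graphs embeddable in a fixed surface.

The kernel uses randomness to find a wall and to choose the weights in Rule~\ref{rule:alg}. We have not derandomized it, although Theorem~\ref{th:obs} is of course unaffected.

A broader question is whether polynomial kernels exist for hitting any finite set of \emph{topological} minors. Our exchange lemma contracts paths freely, so a different argument would be needed.

\appendix

\section{Deferred proofs of Lemmas~\ref{lem:essential} and~\ref{lem:three}}

Let $g$ be given, let $K$ be large, and let $Z$ be a set of $g$ ends of a $K$-fan. Delete the other ends. The unions of one path without its end and one connected set form a bramble of order $K$, and so define a tangle of order $\lfloor K/3\rfloor$. Fewer than $g$ vertices miss one path from $Z$ and one connected set, so (K3) applies to $Z$. The resulting grid orders $Z$ along its first row. Every graph on $Z$ whose edges do not cross in this order is a rooted minor of the fan: draw an edge between columns $i<j$ in row $j-i+1$, and extend each vertex down its column as far as its edges require.

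\begin{proof}[Proof of Lemma~\ref{lem:three}]
Apply the above to the same $g$ ends in the three fans. By two applications of the Erd\H{o}s--Szekeres theorem, the three orders agree up to reversal on at least $g^{1/4}$ ends. Some subdivision of $K_h$ has a three-page book embedding~\cite{BK}. For large $g$, realize one page in each fan.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:essential}]
Call a vertex \emph{essential} if its deletion destroys all $\F$-minors, and suppose that all ends are essential. By the above, $J$ has an arbitrarily large complete ternary tree as a minor, with an end in every branch set. While some vertex is not essential, contract it into a neighbor in its branch set, or delete it if it lies in none. This keeps an $\F$-minor, keeps the tree minor, and keeps the ends essential. Finally all vertices are essential, so by (K2) the treewidth is less than $t_0$. The tree minor provides arbitrarily many disjoint connected subgraphs of pathwidth at least $2t_0$. Call them \emph{thick}.

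Walk down a binary tree decomposition, always to the child that has more thick subgraphs strictly below it. Each step at most halves their number, up to an additive $O(t_0)$. So we find an arbitrarily long chain of nested separations of order at most $t_0$, with a thick subgraph strictly between any two. By Ramsey's theorem, we may assume that the maximum number of disjoint paths between two of the separators is always the same number $q$. Choose a separation of order $q$ between the first and the second, another between the third and the fourth, and so on. Any two of the new separators are joined by $q$ disjoint paths. For two of them, a lower one $Z_1$ and an upper one $Z_2$, the lower sides $J_1\subseteq J_2$, rooted at the separators, have folios of the same size.

Let $z$ lie strictly between $Z_1$ and $Z_2$. If $q$ disjoint $Z_1$--$Z_2$ paths avoided $z$, then the folio of $J_2-z$ would be at least as large as that of $J_1$. It would then equal that of $J_2$, and $z$ would not be essential. So every such $z$ lies in a minimum $Z_1$--$Z_2$ separator.

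These separators form a lattice under coordinatewise minimum and maximum along $q$ fixed disjoint paths. A maximal chain in the lattice covers every such $z$. Indeed, if $z$ lay strictly between consecutive members $C<C'$ and belonged to $C_z$, then $(C\vee C_z)\wedge C'$ would lie strictly between them. The unions of consecutive members thus form a path decomposition, with bags of size at most $2t_0$, of the graph between $Z_1$ and $Z_2$. But that graph contains a thick subgraph, a contradiction.
\end{proof}

\section{Deferred proofs of Rule~\ref{rule:comp} and Lemma~\ref{lem:nest}}

\begin{proof}[Proof that Rule~\ref{rule:comp} preserves the answer]
Let $C$ be unmarked, and let $X$ be a solution of $G-C$ with $|X|\le k$. Put $A=N_G(C)\setminus X$. If $|A|\ge h$, then $h$ vertices of $A$ are adjacent to $h$ marked components that avoid $X$, which gives a $K_{h,h}$ minor. So $|A|<h$.

Suppose that $G-X$ has an $\F$-minor, and take a minimal model. Its branch sets are spanned by trees with at most $h^2$ leaves in total, so it meets at most $|Z|+h^2$ components of $G-Z$. Hence some marked component $C'$ in the group of $C$ for $A$ avoids both $X$ and the model. Replacing $G[C\cup A]$ by $G[C'\cup A]$ yields an $\F$-minor in $G-C-X$, a contradiction.
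\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nest}]
We may enlarge $a$, since children can be discarded afterwards. Put $m=w^a$. It suffices to satisfy (N1) and (N2) with depth $L+1$. Indeed, at most $w^h(k+h)<m$ children of the root are adjacent to all of some $h$ vertices of $S$ that are jointly adjacent to at most $k+h$ children. The subtree of any other child satisfies (N3).

Apply (K4) with $p=k+h$. A $K_p$ minor is outcome (b).

\head{A flat wall.} The bound on $|S|$ does not depend on $r$. So we can choose $w$ first, and then $r=(100m)^{3(L+2)}$. Choose a tree of interior subwalls in which every subwall contains its $m$ children side by side, at distance at least $10m$ from each other and from its perimeter. For a perimeter $C$, the cell consists of $C$ and those components of $G-S-C$ that are adjacent to $C$ and do not contain the outer cycle of the wall. Flatness gives (N1). Every vertex of a layer reaches the outer perimeter within the layer, so layers are connected. Concentric cycles of the wall serve as rings, and the wall provides the paths between them.

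\head{A tree decomposition.} Now let the bags have size at most $t=\poly(k)$, and put $w=\max\{k+2,\,4(h+2)t\}$. We use the following procedure.

Let $P$ be a set with $|N_G(P)|\le w$ that contains $N\ge\ell\cdot\poly(k)$ marked vertices. Make the decomposition binary. Choose $O(\ell)$ nodes, closed under least common ancestors, so that each remaining subtree holds at most $N/(4\ell)$ marked vertices outside the chosen bags. There are $O(\ell)$ such subtrees, each adjacent to at most two chosen nodes. Hence $\ell$ of them hold $\Omega(N/\ell)$ marked vertices each. The vertices of $P$ held by a subtree form a union of components of $G-Z$, where $Z$ consists of $N_G(P)$ and at most two bags. Unless Rule~\ref{rule:comp} applies, there are only $\poly(k)$ components. So we obtain $\ell$ disjoint connected subsets of $P$, called \emph{seeds}, each with at most $2t$ neighbors in $P$ and at least $N/(\ell\cdot\poly(k))$ marked vertices.

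First mark all vertices and take $k+1$ seeds in $V(G)$. If each has a $K_h$ minor, we have outcome (b). Otherwise let $P_0$ be a seed without one, and put $S=N_G(P_0)$.

We proceed in phases $j=0,1,\dots$. Phase $j$ starts with a root cell inside $P_0$ whose $G$-neighbors all lie in $S$, and with $j$ vertices of $P_0\cap S$. The root cell contains $N_j$ disjoint connected sets, called \emph{elements}, each adjacent to all these $j$ vertices. We mark one vertex of each element. In phase $0$ the root is $P_0$ and the elements are single vertices. We put $N_h=h$, so phase $h$ is never reached. We let $N_j=(N_{j+1}\cdot\poly(k))^{L+2}$, large enough that all seeds below contain more than $2w$ marked vertices. As they have at most $2w$ neighbors in $G$, each contains a whole element.

To construct the children of a cell $P$, put $\ell_1=(m+2)^{L+2}$ and $\ell_2=wN_{j+1}+m$, and take $\ell_1\ell_2+1$ seeds in $P$. Fix one of them, $U_0$. For every other seed $U$, let $\hat U$ be $P$ minus the component of $G[P]-U$ that contains $U_0$. Both $\hat U$ and $P\setminus\hat U$ are connected, and $\hat U$ has at most $2t$ neighbors in $P$. Any two of the sets $\hat U$ are nested or disjoint. So there are $\ell_2$ disjoint ones or a chain of $\ell_1$.

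Suppose that $\ell_2$ are disjoint. If some $z\in N(P)$ is adjacent to $N_{j+1}$ of them, start phase $j+1$. Its root is $P$, its elements are these sets, its new vertex is $z$, and $N(P)$ is added to $S$. Otherwise $m$ of the sets have no neighbor in $N(P)$, and they become the children of $P$. If this succeeds down to depth $L+1$, we have a narrow nest with connected layers.

Suppose that we meet a chain $\hat U_1\supset\dots\supset\hat U_{\ell_1}$. Discard the cells built so far and add $N(P)$ to $S$. Let $L_i=P\setminus\hat U_i$, and let $R_i$ be the component of $G[P]-U_i$ that contains $U_{i+1}$. For $i\le i'<\ell_1$ put $P[i,i']=P\setminus(L_i\cup R_{i'})$. This set is connected and has at most $4t$ neighbors in $P$, and disjoint intervals give disjoint sets. For $i_1<i_2\le i_2'<i_1'$, the set $P[i_1,i_1']$ contains $N[P[i_2,i_2']]$. The difference of the two sets consists of the connected sets $L_{i_2}\setminus L_{i_1}$ and $R_{i_2'}\setminus R_{i_1'}$. Start with an interval of length $(m+2)^{L+1}$. Recursively cut each interval into $m+2$ equal ones and drop the first and the last. This gives a narrow nest with two sides.

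The set $S$ starts with at most $2t$ vertices and grows at most $h$ times, each time by at most $2t$. All leaves are connected and have at least two vertices, so each contains an edge.
\end{proof}

\section{Deferred proof of Lemma~\ref{lem:few}}\label{app:few}

\subsection{Constants and conventions}

Put $\gamma=s+2c^2(s+1)$ and $\alpha=1/(\gamma+1)$. Let $\theta_0>0$ be sufficiently small in terms of these constants and the one in (K5). Define $\varepsilon$ by $\theta_0^\varepsilon=1/2$. We may assume that $\varepsilon\le\min\{\alpha/8,\,1/(2s^2+2)\}$. Put
\[ \eta=\theta_0^6/3,\qquad \xi=3\gamma\eta^{-1}(c\eta^{-1}+d+2). \]
Let $\omega$ be sufficiently large in terms of all these constants, and let $D\ge\max\{8/\varepsilon,\,13s^2+15\}$ be an integer.

We maintain a region $(R,T)$ and a set $\Omega$ of edges of the batch whose collars lie in $R\setminus T$. Writing $b=|T|$ and $N=|\Omega|$, we keep
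\[ N\ge (k+2)b^D . \]
Initially $(R,T)=(N[P],N(P))$. Put $\Pi=G[R]$. In this appendix neighborhoods are taken in $\Pi$. The core of each edge of $\Omega$ has $\omega$ disjoint paths to $T$, so $b\ge\omega$. We shall use numbers $\theta$ with $b^{-s^2-1}\le\theta\le\theta_0$. For these, $b\theta^\varepsilon\ge\sqrt b$, and every quantity that is $O(b\theta^{-4})$ is at most $\theta^8N$.

We choose one end of each edge of $\Omega$ as its \emph{representative}, and identify sets of edges with their representatives. The \emph{rank} of such a set is the maximum number of disjoint paths from it to $T$ in $\Pi$. A set $Z$ meets at most $|Z|$ collars.

For $Z\supseteq T$, a component of $\Pi-Z$ is \emph{wide} if it has at least $\omega/3$ neighbors. Every component that contains a collar is wide. Contracting the wide components and applying (K1) gives:
\begin{itemize}
\item[(W)] $\Pi-Z$ has at most $6\kappa|Z|/\omega$ wide components, and their numbers of neighbors sum to at most $2\kappa|Z|$.
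\end{itemize}

A pair of functions $x,y\colon R\to[0,1]$ is \emph{anchored} if
\begin{itemize}
\item $x(z')\le x(z)+y(z)$ whenever $z$ and $z'$ are adjacent, and
\item there is a flow into $T$ in which each $z\notin T$ supplies at most $y(z)$, the total supply is at least $\sum_{z\notin T}y(z)-\xi$, and at most $\gamma x(z)$ units enter each vertex $z\in R$.
\end{itemize}
These are linear constraints. A set $U$ is \emph{anchored} if the indicator functions of $U$ and $N(U)$ form an anchored pair. Thus nearly all of the boundary of $U$ can be routed to $T$ through $U$ with constant congestion.

\subsection{The parts of a minimum solution}

\begin{lemma}\label{lem:structure}
Let $G'$ arise by deleting or contracting $e=uv\in\Omega$. Let $X$ be a minimum solution of $G'$ with $|X|\le k$ and surviving hubs $A$. There is a set $Y^*\supseteq T\cup\{u,v\}$ of at most $8cb$ vertices with the following property. Take between one and $s$ components of $\Pi-Y^*$, each with at least $2\eta N$ representatives. Then there are at most $s$ parts for $X$ that contain them, such that every component $C$ of $\Pi-Y^*$ satisfies one of the following:
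\begin{itemize}
\item[(a)] $C$ lies in one of the parts;
\item[(b)] some anchored set, disjoint from the parts, contains all but $O(b)$ representatives of $C$.
\end{itemize}
\end{lemma}
\begin{proof}
The pair $(R\setminus(X\cup T),\emptyset)$ is a part for the solution $X\cup T$. By Lemma~\ref{lem:exchange}, $G'$ has a solution of size at most $|X\setminus R|+b$. Hence $|X\cap R|\le b$.

\head{Pieces.} Call a vertex set \emph{heavy} if it contains at least $\eta N$ representatives. We maintain a set $E$ of \emph{shared} vertices and a family of \emph{pieces} $(V,Y)$ in $G'[R]-X$. Each piece satisfies $V\cap(T\cup E)\subseteq Y\subseteq V$, and all neighbors of $V\setminus Y$ lie in $V\cup X$. The sets $V\setminus E$ are heavy and pairwise disjoint. We start with $E=\emptyset$ and the single piece $(R\setminus X,T\setminus X)$. A path is \emph{proper} if none of its vertices, except possibly the first, lies in $E$.

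Consider a piece and sets $Z\subseteq Y$, $W\subseteq V$ with $|W|<|Z|\le c$. Let $H$ be the set reachable from $Z\setminus W$ by proper paths in $G'[V]-W$. Suppose that $V\setminus(H\cup W\cup E)$ is heavy, and choose such sets with $|Z|$ minimum. We perform one of two steps.
\begin{itemize}
\item \emph{Push.} If $H\setminus E$ is not heavy, replace the piece by $(V\setminus H,\,(Y\setminus H)\cup W)$.
\item \emph{Split.} Otherwise replace it by two pieces with vertex sets $V\setminus(H\setminus E)$ and $H\cup W\cup(V\cap E)$. The ports of each are its old ports and $W$. Then add $W$ to $E$.
\end{itemize}
Both steps preserve the stated properties. For each $z\in Z$, the set $Z\setminus\{z\}$ is linked to $W$ by proper paths. Otherwise Menger's theorem gives a smaller separator inside $H\cup W$, and hence a step with smaller $Z$. In particular $|W|=|Z|-1$, and apart from their last vertices these paths lie in $H$.

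There are at most $1/\eta$ pieces at any time, so there are fewer than $1/\eta$ splits and $|E|\le c/\eta$. A split increases the total number of ports by at most $2c/\eta$, and a push decreases it. So the process stops after at most $2b$ steps. From now on $E$ denotes the final set of shared vertices.

\head{The set $Y^*$.} Start with $T\cup(X\cap R)\cup\{u,v\}$ and all sets $W$ used above. These are at most $4cb$ vertices. While some component $C$ of $\Pi-Y^*$ contains a set $W$ of fewer than $d$ vertices such that $C\setminus W$ contains two wide components of $\Pi-(Y^*\cup W)$, add $W$ to $Y^*$. Each addition increases the number of wide components. By (W), $|Y^*|\le 4cb+6\kappa d|Y^*|/\omega$, so $|Y^*|\le 8cb$.

\begin{claim}\label{cl:wide}
Let $C$ be a component of $\Pi-Y^*$ that contains a collar, and let $|W|<d$. Then one component $C_W$ of $\Pi[C]-W$ meets the core of every edge of $\Omega$ whose collar lies in $C$. In particular, $C_W$ contains all but $O(b)$ representatives of $C$.
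\end{claim}
\begin{proofof}
Take $\omega$ disjoint paths from such a core to $T$, meeting the core only in their first vertices. At least $\omega/3$ of them avoid $W$ and lie on the same side. Some layer of the collar avoids $W$, and it connects these paths. So they start in one wide component, and by the choice of $Y^*$ there is only one in $C\setminus W$. It contains each representative of $C$ whose collar avoids $Y^*\cup W$.
\end{proofof}

Let $C$ be one of the given components. It is heavy and avoids all sets $W$ of the process, so it is never discarded by a push. Thus it lies in $V\setminus Y$ for a final piece $(V,Y)$. Take an edge of $\Omega$ whose collar lies in $C$, and let $Q$ be its core. Suppose that some $Z\subseteq Y$ with $|Z|\le c$ is not linked to $Q$ by proper paths in $G'[V]$. Then a set $W$ with $|W|<|Z|$ meets all these paths. The corresponding set $H$ misses the heavy set $C_W$, so another step is possible, a contradiction. Hence $(V,Y)$ is a part.

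Let $(V_1,Y_1),(V_2,Y_2),\dots$ be the at most $s$ distinct parts obtained in this way, and put $V^*=\bigcup_iV_i$. By Lemma~\ref{lem:exchange} and the minimality of $X$, for each $i$ there is a linkage $\mathcal P_i$ from $X\cap R$ to $T$ that avoids $V_i$.

Now let $C$ be a component of $\Pi-Y^*$ that violates (a). All ports belong to $Y^*$, so $C$ avoids $V^*$. We may assume that $C$ contains a collar, since otherwise the empty set satisfies (b). Let $Q$ be the corresponding core. Call $z\in (X\cap R)\setminus T$ \emph{exceptional} if one of its paths in the linkages $\mathcal P_i$ meets $E$. There are at most $s|E|$ exceptional vertices. Call any other $z\in(X\cap R)\setminus T$ \emph{enclosed} if, for every $i$, the second vertex of its path in $\mathcal P_i$ lies in $V^*$.

\begin{claim}\label{cl:enclosed}
In $G'[R]-V^*$, some set $W_0$ of fewer than $d$ vertices separates the enclosed vertices from $Q$.
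\end{claim}
\begin{proofof}
Otherwise $d$ enclosed vertices are linked to $Q$ in that graph. For each of them, its path in $\mathcal P_1$ steps into some $V_j$, and its path in $\mathcal P_j$ steps into some $V_{j'}$ with $j'\ne j$. For $16K$ of them, the pair $(j,j')$ is the same and the paths to $Q$ lie on the same side of $Q$.

Follow their paths in $\mathcal P_1$ through $V_j\setminus E$ to the first port. These $16K$ ports are linked to the core of $V_j$ within $V_j\setminus E$. A set of fewer than $8K$ vertices misses both paths belonging to one of our vertices. So $8K$ of them are linked to that core by paths that lie in $V_j\setminus E$ after the first vertex. Keep $4K$ whose paths lie on one side of the core. Doing the same in $V_{j'}$ leaves $K$ vertices. With the layers of the three collars, we obtain three $K$-fans with these ends. Apart from the ends, they lie in $V_j\setminus E$, in $V_{j'}\setminus E$, and outside $V^*$. By Lemma~\ref{lem:three}, $G'[R]$ has a $K_h$ minor, although the nest is narrow.
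\end{proofof}

Let $U_0$ be the component of $G'[R]-V^*-W_0$ that contains $C_{W_0}$. It contains no enclosed vertex. Put $\Xi=E\cup W_0\cup\{u,v\}$ and $U=U_0\setminus(X\cup\Xi)$. Then $U\supseteq C_{W_0}$, and it remains to show that $U$ is anchored.

\head{The flow.} Every vertex of $N(U)\setminus(T\cup\Xi)$ is a port of some $V_i$ or lies in $X\cap U_0$. We send one unit from each of them, except the exceptional ones. A port sends its unit to a neighbor in $U$, where it waits. A vertex of $X$ chooses a linkage $\mathcal P_i$ in which its second vertex is outside $V^*$. Its unit follows that path to $T$, or waits at the last vertex before the path first enters $V^*$.

Each waiting unit thus sits at a vertex $z'\notin V^*\cup X$ and is associated with a neighbor $z\in V^*\setminus E$. At most $s+1$ units are associated with the same $z$. A split never separates $z$ from a neighbor in its piece. So there was a push with $z'\in H$ and $z\in W$, and we assign the unit to that push. Each push is assigned at most $c(s+1)$ units.

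Now go through the pushes in reverse order, moving loads between ports. Any flow that reaches $E$ is dropped. At a push, divide the load on each vertex of $W$ evenly among the $|Z|$ linkages from $W$ to the sets $Z\setminus\{z\}$, and send it along them. Also send the units assigned to this push through $H$ to $Z\setminus W$. By induction, every load is at most $c^2(s+1)$, because
\[ (1-1/c)\,c^2(s+1)+c(s+1)=c^2(s+1). \]
A port outside $T\cup E$ was created by an earlier push, so in the end all load that was not dropped is on $T$. At a push, flow enters only vertices of $H$, and at most $2c^2(s+1)$ units enter each of them. A vertex outside $E$ lies in $H$ for at most one push, and then it is not in $V^*$. A vertex of $E$ does so for at most $1/\eta$ pushes.

Finally drop all flow that reaches $\Xi$. Including the paths of the $\mathcal P_i$, at most $\gamma$ units enter each remaining vertex. After its first vertex, each surviving flow path avoids $V^*\cup X\cup\Xi$, and so it stays in $U$. The unrouted amount is at most $|\Xi|+s|E|+\gamma|\Xi|/\eta\le\xi$.
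\end{proof}

\subsection{Clusters}

\begin{lemma}\label{lem:cluster}
Given $\Omega_1\subseteq\Omega$ and $\theta$, one can find in polynomial time either a set of at least $\theta^7N$ representatives of rank at most $b\theta^\varepsilon$, or disjoint \emph{clusters} $\Psi\subseteq\Omega_1$ such that:
\begin{itemize}
\item[(a)] each cluster has size at least $\theta^6N$, and they cover all but $\theta N$ members of $\Omega_1$;
\item[(b)] every subset of $\Psi$ of size at least $|\Psi|/10$ has rank greater than $b\theta^\varepsilon/20$;
\item[(c)] for every $Z\subseteq R$, all but $3\theta^3N|Z|/b$ clustered representatives lie in a component of $\Pi-Z$ that contains more than two thirds of their cluster.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\nu=b/(\theta^3N)$, and let the weight of a set be its number of members of $\Omega_1$. Start with the single block $R\setminus T$. Apply (K5) to each block of weight at least $\theta^6N$. It either certifies that all separations of the block have ratio at least $\nu$, or finds one of ratio $O(\nu)$. In the second case, delete the separator and let the two remaining sides be blocks. As $\nu$ is tiny, the separator has size $O(\nu)$ times the weight of the lighter remaining side. A representative is on the lighter side $O(\log(1/\theta))$ times. So $T$ and all deleted vertices form a set $Z_0$ with $|Z_0|\le b\theta^{-7/2}$. The clusters are the intersections of $\Omega_1$ with the final blocks of weight at least $\theta^6N$.

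If (a) fails, then at least $\theta N/2$ members of $\Omega_1$ lie in wide components of $\Pi-Z_0$ of weight less than $\theta^6N$. From these components we can form $\theta^{-5}/5$ disjoint groups, each of weight at least $\theta^6N$. By (W), one group has at most $10\kappa|Z_0|\theta^5\le b\theta^\varepsilon$ neighbors. This is the first outcome.

For (b), put $\rho=b\theta^\varepsilon$ and minimize $\operatorname{rank}(\Psi')-\rho|\Psi'|/|\Psi|$ over $\Psi'\subseteq\Psi$. This is a minimum cut computation. If the minimum is at most $-\rho/20$, then the minimizer has size at least $|\Psi|/20$ and rank at most $\rho$, which is the first outcome. Otherwise (b) holds.

For (c), consider the block of a cluster $\Psi$, and let $Z'$ be its intersection with $Z$. If a component of the block minus $Z'$ has more than two thirds of $\Psi$, then the rest of $\Psi$ has size at most $|Z'|/\nu$. Otherwise $Z'$ is the separator of a separation with at least a third of $\Psi$ on each side, so $|\Psi|\le3|Z'|/\nu$. Now sum over the blocks.
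\end{proof}

Call a cluster $\Psi$ \emph{exposed} if some anchored pair $(x,y)$ satisfies $\sum_{z\in\Psi}x(z)\ge|\Psi|/2$ and $\sum_{z\in\Omega_1}x(z)\le\theta N$. This can be tested by linear programming.

\begin{lemma}\label{lem:exposed}
The exposed clusters have total size less than $\theta^{1/2}N$.
\end{lemma}
\begin{proof}
Suppose not, and fix a witnessing pair for each exposed cluster. Choose an exposed cluster at random, with probability proportional to its size. Let $(p,q)$ be the expectation of its pair, which is again anchored. For $0<\tau\le1$ define
\[ L_\tau=\{z\notin T: p(z)+q(z)<\tau\},\qquad C_\tau=T\cup\{z:p(z)<\tau\le p(z)+q(z)\}. \]
A neighbor $z$ of $L_\tau$ has $p(z)<\tau$, and so lies in $C_\tau$. All flow supplied in $L_\tau$ enters such a neighbor. Hence
\begin{equation}\label{eq:deep}
\sum_{z\in L_\tau}q(z)\le\xi+\gamma\tau|C_\tau| .
\end{equation}
Let $\Phi(\sigma)=\int_0^\sigma|C_\tau|\,\mathrm d\tau$. A vertex $z\in L_\sigma$ contributes at most $q(z)$ to this integral, a vertex of $C_\sigma$ at most $\sigma$, and any other vertex nothing. By~\eqref{eq:deep}, the piecewise linear function $\Phi$ satisfies
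\[ \Phi(\sigma)\le\xi+(\gamma+1)\sigma\Phi'(\sigma) \]
wherever it is differentiable. So $(\Phi(\sigma)-\xi)\sigma^{-\alpha}$ is non-decreasing. At most $\gamma b$ units enter $T$, which gives $\Phi(1)\le\xi+(\gamma+1)b$. With $\sigma=\theta^{1/4}$ we obtain
\[ \Phi(\sigma)\le\beta:=\xi+(\gamma+1)b\,\theta^{\alpha/4}. \]
Thus some $\tau\in[\sigma/2,\sigma]$ has $|C_\tau|\le2\beta/\sigma$. For this $\tau$, the sum in~\eqref{eq:deep} is at most $3\gamma\beta$.

The sum of $p+q$ over $\Omega_1$ is at most $2\theta N$. So at most $4\theta^{3/4}N$ members of $\Omega_1$ lie outside $L_\tau$. This is at most $1/20$ of the total size of the exposed clusters.

Draw $M=\lfloor1/(20\sigma)\rfloor$ independent random clusters $\Psi_i$, with pairs $(x_i,y_i)$, and independent uniform thresholds $t_i\in[0,1]$. Put
\[ U_i=\{z\in L_\tau:x_i(z)>t_i\},\qquad Z=C_\tau\cup\bigcup_i N(U_i). \]
A vertex $z\in L_\tau$ lies in $U_i$ with probability $p(z)<\sigma$, and in $N(U_i)$ with probability at most $q(z)$. So the expectation of $|Z|$ is at most $2\beta/\sigma+3\gamma\beta M\le 100\gamma\beta M$.

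Call a member of $\Psi_i$ \emph{private} if it lies in $U_i$ and in no other $U_j$. The expected fraction of private members in $\Psi_i$ is at least $1/2-1/20-M\sigma\ge 2/5$. By Markov's inequality, $|Z|>1000\gamma\beta M$ has probability at most $1/10$. So in some outcome $|Z|\le1000\gamma\beta M$ and the average private fraction is at least $3/10$. Then at least $M/8$ indices $i$ have a private fraction of at least $1/5$.

For each such $i$, discard the private members whose collars meet $Z$. At least $|\Psi_i|/10$ remain, and they lie in wide components of $\Pi-Z$. These components are contained in $U_i$, so different indices use different components. By (W), for some $i$ they have at most $16000\kappa\gamma\beta$ neighbors in total. By the choice of $\theta_0$ and $\omega$, this is less than $b\theta^\varepsilon/20$, contrary to Lemma~\ref{lem:cluster}(b).
\end{proof}

\subsection{Completing the proof}

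\begin{proof}[Proof of Lemma~\ref{lem:few}]
Start with $\Omega_1=\Omega$, and run rounds with $\theta=\theta_0,\theta_0^2,\theta_0^4,\dots$. Stop after the first round in which $\theta^2\le1/(8b^{s^2})$. All these values of $\theta$ are in the permitted range. In each round, apply Lemma~\ref{lem:cluster} and remove the unclustered members from $\Omega_1$. In each round but the first, also remove the exposed clusters.

Suppose that Lemma~\ref{lem:cluster} returns a set of small rank instead. Take a minimum separator $T'$ between this set and $T$, and let $R'$ be the set that $T'$ separates from $T$. Then $(R',T')$ is a region. At least $\theta^7N-b\ge\theta^8N$ edges of the set have their collars in $R'\setminus T'$, and
\[ \theta^8N\ge(k+2)(b\theta^\varepsilon)^D\ge(k+2)|T'|^D. \]
We restart with this region and these edges. Each restart at least halves $b$, so eventually all rounds are completed. Let $\Omega^*$ be the final $\Omega_1$. By Lemma~\ref{lem:exposed}, a round removes at most $2\theta^{1/2}N$ members. Hence $|\Omega^*|\ge N/2$, which gives (a).

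For (b), let $G'$ and $X$ be given, and take $Y^*$ from Lemma~\ref{lem:structure}. Consider the components of $\Pi-Y^*$ that contain more than two thirds of a cluster of the first round. There is at least one, by Lemma~\ref{lem:cluster}(c). Each has at least $2\eta N$ representatives and is wide. By Lemma~\ref{lem:cluster}(b), each has more than $b/40$ neighbors. By (W), there are at most $2\kappa\cdot8cb\cdot40/b=s$ of them. Take the parts that Lemma~\ref{lem:structure} provides for these components, and call an edge \emph{covered} if it lies inside one of the parts.

We show that after the round with parameter $\theta$, at most $\theta^2N$ edges of $\Omega_1$ are uncovered. It is enough to show that every component $C$ of $\Pi-Y^*$ that contains more than two thirds of a retained cluster lies in a part. Indeed, by Lemma~\ref{lem:cluster}(c), the number of uncovered edges is then at most $24c\theta^3N+|Y^*|\le\theta^2N$.

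In the first round this holds by the choice of the parts. In a later round, at most $\theta N$ edges of $\Omega_1$ are uncovered at the start, by induction. If $C$ did not lie in a part, Lemma~\ref{lem:structure}(b) would give an anchored set that contains at least half of the cluster. Being disjoint from the parts, it would contain at most $\theta N$ members of $\Omega_1$. So the cluster would be exposed and would have been removed.

After the last round, at most $N/(8b^{s^2})\le|\Omega^*|/(4b^{s^2})$ edges of $\Omega^*$ are uncovered, as required.
\end{proof}

\end{document}
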